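\documentclass[a4paper,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{lmodern}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{definition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{qst}[thm]{Question}

\title[\.Zuk's criterion in Banach spaces]{\.Zuk's criterion in uniformly curved and uniformly convex Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
De Laat and de la Salle showed that a group acting geometrically on a simplicial $2$-complex has the fixed point property on a uniformly curved Banach space $X$ if the links have a sufficiently good two-sided spectral gap. We prove that a one-sided gap suffices, as in \.Zuk's criterion for property (T), without any partiteness assumption. For $L^p$-spaces, we require the second eigenvalue of the links to be at most $e^{-Cp}$, which is optimal up to the value of $C$.

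We then show that the criterion does not extend to all uniformly convex spaces: there is one such space on which hyperbolic groups with arbitrarily good two-sided links act without fixed points. In particular, a superreflexive space need not be uniformly curved, which answers a question of Pisier.

By the same method, every sequence of finite graphs with bounded degree and girth tending to infinity embeds coarsely into a uniformly convex space. Hence not every expander is a super-expander.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
A group has property (F$_X$), for a Banach space $X$, if each of its actions on $X$ by affine isometries has a fixed point \cite{BFGM}. For countable groups and Hilbert spaces this is Kazhdan's property (T), and it can be verified locally. By the criterion of \.Zuk and Ballmann--\'Swi\k{a}tkowski \cite{Zuk,BS}, a group acting properly and cocompactly on a simplicial $2$-complex has property (T) if the random walk on every link has second largest eigenvalue less than $\frac12$.

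De Laat and de la Salle \cite[Theorem A]{LS} extended this criterion to the uniformly curved spaces of Pisier \cite{Pis10}, a class of superreflexive spaces that contains the $L^p$-spaces for $1<p<\infty$. They obtain (F$_X$) when all non-trivial eigenvalues of the links, including the negative ones, are small in absolute value. The full Banach space analogue of \.Zuk's criterion would go further in two respects. It would put no condition on the negative eigenvalues, and it would apply to every superreflexive space. We prove that the first extension holds and that the second one fails.

\subsection{Statement of the main results}
Banach spaces are complex. By a \emph{$2$-complex} we mean a connected, locally finite simplicial complex of dimension $2$ whose vertex links are connected. An action on it is \emph{geometric} if it is simplicial, properly discontinuous and cocompact. For a finite connected graph $L$, let $A_L$ be the Markov operator of the random walk, $\nu$ the stationary measure, $P_L$ the projection $f\mapsto\int f\,d\nu$, and $\mu_2(L)$ the second largest eigenvalue of $A_L$.

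\begin{thmA}\label{thm:onesided}
For every uniformly curved Banach space $X$ there is an $\varepsilon(X)>0$ with the following property. If $\Gamma$ acts geometrically on a $2$-complex all of whose links $L$ satisfy $\mu_2(L)\le\varepsilon(X)$, then $\Gamma$ has property (F$_X$).

If $X$ is a subquotient of a strictly $\theta$-Hilbertian space, one can take $\varepsilon(X)=e^{-C/\theta}$, where $C$ is universal. In particular, one can take $\varepsilon(L^p)=e^{-Cp}$ for $2\le p<\infty$.
\end{thmA}

Under this hypothesis $A_L-P_L$ may have norm $1$. We therefore work with the \emph{Green operator}
\[
 G_L=(1-A_L+P_L)^{-1}-1,
\]
and deduce Theorem \ref{thm:onesided} from a criterion that is valid in every Banach space.

\begin{thmA}\label{thm:green}
Let $X$ be a Banach space and $1\le p<\infty$. If $\Gamma$ acts geometrically on a $2$-complex all of whose links $L$ satisfy $\|G_L\|_{B(L^p(L,\nu;X))}<1$, then $\Gamma$ has property (F$_X$).
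\end{thmA}

An eigenvalue $\mu\ne1$ of $A_L$ gives the eigenvalue $\mu/(1-\mu)$ of $G_L$. So for Hilbert spaces and $p=2$, the hypothesis of Theorem \ref{thm:green} is exactly \.Zuk's condition $\mu_2(L)<\frac12$.

The next theorem marks the limits of such criteria. They persist even if one assumes a two-sided gap.

\begin{thmA}\label{thm:counter}
\begin{enumerate}[(i)]
\item There is a uniformly convex Banach space $X$ with the following property. For every $\varepsilon>0$, there is a hyperbolic group without property (F$_X$) that acts geometrically on a $2$-complex all of whose links satisfy $\|A_L-P_L\|_{B(L^2(L,\nu))}\le\varepsilon$.
\item For every sufficiently large $p$, there is such a group for $X=\ell^p$ and $\varepsilon=6\cdot2^{-p/4}$.
\end{enumerate}
\end{thmA}

Part (ii) shows that the exponential rate in Theorem \ref{thm:onesided} is the correct one. Comparing part (i) with Theorem \ref{thm:onesided} answers a question of Pisier \cite{Pis10}.

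\begin{corA}\label{cor:pisier}
There is a uniformly convex Banach space that is not uniformly curved. In particular, it is not isomorphic to a subquotient of a $\theta$-Hilbertian space for any $\theta>0$.
\end{corA}

The space in Theorem \ref{thm:counter} is built by gluing Hilbertian seminorms that are defined only on vectors of small support. The same construction has the following consequence.

\begin{thmA}\label{thm:girth}
Let $(L_n)$ be a sequence of finite connected graphs with uniformly bounded degrees and girth tending to infinity. Then $(L_n)$ embeds coarsely into a uniformly convex Banach space $X$. That is, there are $1$-Lipschitz maps $f_n\colon L_n\to X$ and a function $\omega$ tending to infinity such that $\|f_n(x)-f_n(y)\|\ge\omega(d(x,y))$ for all $n$ and all $x,y\in L_n$.
\end{thmA}

This applies to the Ramanujan graphs of \cite{LPS}, which are therefore expanders but not super-expanders. Whether such expanders exist, and whether super-expanders can have large girth, were open problems (see \cite{Pis10,MN}).

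\subsection{Relation to other work}
The closest predecessors of Theorems \ref{thm:onesided} and \ref{thm:green} are due to Oppenheim. In \cite{OppG}, he obtained (F$_X$) for reflexive $X$ when $A_L-P_L$ has norm less than $\frac12$ on $L^2(L,\nu;X)$. This improved the two-sided threshold for $L^p$ from $e^{-Cp^2}$ in \cite{LS} to $e^{-Cp}$. His hypothesis implies that of Theorem \ref{thm:green}, by a Neumann series. In \cite{OppP}, he proved a one-sided criterion for partite complexes, where the only large negative eigenvalue of a link is $-1$ and the proof uses the global colouring. Both articles also treat locally compact groups and higher dimensions, which we do not. Negative eigenvalues coming from an explicit partition also play a role in his recent work on random groups \cite{OppT}. Theorem \ref{thm:onesided} needs no information on the negative spectrum. It includes the extension to bipartite links proposed at the end of \cite[Section 4]{LS}.

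Buhai, Hua, Steurer and V\'ari-Kakas \cite{BHSV} bounded the number of significantly negative eigenvalues of a one-sided expander. We need a bound of a different kind, with a numerical constant below $1$ (Proposition \ref{prp:negative}).

Super-expanders were constructed by Lafforgue \cite{Laf} and by Mendel and Naor \cite{MN}. Expanders never embed coarsely into uniformly curved spaces \cite{Pis10} or into Banach lattices of finite cotype (see \cite{Pol} for sharp estimates). As noted in the introduction of \cite{OppT}, all previously known superreflexive spaces appear to be isomorphic to subquotients of $\theta$-Hilbertian spaces.

Our construction uses three classical ideas: the logarithmic twisting of Kalton and Peck \cite{KP}, Kalton's observation that non-trivial type forces local convexity \cite{Kal}, and the analytic family of operators on trees of Pytlik and Szwarc \cite{PS}. Every hyperbolic group acts properly on some $\ell^p$ \cite{Yu}. The point of Theorem \ref{thm:counter}(i) is that the space does not depend on the group.

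\subsection{Organization of the article}
Section \ref{sec:prelim} collects facts on Banach spaces. We estimate the Green operator in Section \ref{sec:green} and prove Theorems \ref{thm:green} and \ref{thm:onesided} in Section \ref{sec:fixed}. Section \ref{sec:gluing} contains the gluing construction. It is applied to graphs in Section \ref{sec:girth}, where Theorem \ref{thm:girth} is proved. Theorem \ref{thm:counter} is proved in Section \ref{sec:actions}.

\section{Preliminaries on Banach spaces}\label{sec:prelim}
We write $a\lesssim b$ if $a\le Cb$ for a universal constant $C$. In particular, $C$ never depends on the degree of a graph.

\subsection{Superreflexivity and uniform convexity}\label{subsec:convex}
In a reflexive space, the two iterated limits of $\langle\xi_i,x_j\rangle$ agree whenever they exist, for bounded sequences of vectors $x_j$ and functionals $\xi_i$. This follows by taking weak cluster points. By a theorem of James \cite{James}, if $X$ is not superreflexive, then for every $n$ there are vectors $x_1,\dots,x_n$ and functionals $\xi_1,\dots,\xi_n$ of norm at most $1$ with $\langle\xi_i,x_j\rangle=\frac12 1_{i\le j}$.

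For $2\le q<\infty$ and $0<\rho\le1$, call a norm \emph{$(q,\rho)$-convex} if
\[
 \Big\|\frac{x+y}2\Big\|^q+\rho^q\Big\|\frac{x-y}2\Big\|^q\le\frac{\|x\|^q+\|y\|^q}2\qquad\text{for all }x,y.
\]
This property implies uniform convexity, and it passes to subspaces and $\ell^q$-sums. Every superreflexive space has an equivalent $(q,\rho)$-convex norm for some $q$ and $\rho$ \cite{Pis75}. If a group acts linearly on a $(q,\rho)$-convex space by operators of norm at most $K$, then the invariant norm $\sup_g\|gx\|$ is $(q,\rho/K)$-convex. In particular, a superreflexive space has an equivalent uniformly convex norm that is preserved by all its linear isometries (see \cite[Proposition 2.3]{BFGM} and \cite[Section 5]{LS}).

\subsection{Complex interpolation}\label{subsec:interpolation}
We use the complex method \cite{BL}. If $X_1$ is $(q,\rho)$-convex and $X_0$ is arbitrary, then $(X_0,X_1)_\theta$ is $(q/\theta,\rho)$-convex. Indeed, the map $(x,y)\mapsto(\frac{x+y}2,\rho\frac{x-y}2)$ is a contraction from $L^q(\{\pm1\};X_1)$ to $X_1\oplus_qX_1$, and from $L^\infty(\{\pm1\};X_0)$ to $X_0\oplus_\infty X_0$.

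When $X_1$ is a Hilbert space, $(X_0,X_1)_\theta$ is called strictly $\theta$-Hilbertian. An example is $L^p$ for $p\ge2$, with $\theta=2/p$.

\subsection{Uniform curvedness}
For an operator $T$ between $L^2$-spaces, let $\|T\|_X$ be the norm of $T\otimes\mathrm{id}_X$ on $X$-valued $L^2$-functions. Let $\Delta_X(t)$ be the supremum of $\|T\|_X$ over all $T$ that are contractive on $L^1$ and on $L^\infty$ and have norm at most $t$ on $L^2$. The space $X$ is \emph{uniformly curved} if $\Delta_X(t)\to0$ as $t\to0$. For subquotients of $\theta$-Hilbertian spaces, interpolation gives $\Delta_X(t)\le t^\theta$ \cite{Pis10}.

Let $(V,\nu)$ be a finite probability space. For an operator $T$ on $L^2(V,\nu)$, let $T^{\mathrm{abs}}$ be obtained by taking absolute values of the matrix entries. By the triangle inequality,
\begin{equation}\label{eq:HS}
 \|T\|_X\le\|T^{\mathrm{abs}}\|\le\|T\|_{\mathrm{HS}}\qquad\text{for every Banach space }X.
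\end{equation}

\begin{lem}\label{lem:density}
If $T$ is self-adjoint and $\|T^{\mathrm{abs}}\|<4$, then $\|T\|_X\le4\Delta_X(\|T\|/4)$.
\end{lem}
\begin{proof}
This is the usual change of density. The positive function $h=\sum_{n\ge0}(T^{\mathrm{abs}}/4)^n1$ satisfies $T^{\mathrm{abs}}h\le4h$. Hence $f\mapsto T(hf)/(4h)$ is contractive on $L^\infty$. It is self-adjoint on $L^2(h^2\nu)$, so it is also contractive on $L^1(h^2\nu)$. Finally, $f\mapsto hf$ is an isometry from $L^2(h^2\nu;X)$ onto $L^2(\nu;X)$.
\end{proof}

\section{Graphs, negative eigenvalues and Green operators}\label{sec:green}
Fix a finite connected graph $L$, and drop it from the notation $A_L,P_L,G_L$. All integrals are with respect to $\nu$.

\subsection{The negative spectrum of a one-sided expander}
\begin{prp}\label{prp:negative}
There is a universal $c\in(0,1)$ with the following property. Let $0<\delta<1$, suppose that $\mu_2(L)\le c\delta^{30}$, and let $-\lambda_1,\dots,-\lambda_m$ be the eigenvalues of $A$ below $-\delta$, with multiplicity. Then
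\[
 \sum_i\lambda_i^2\le2\qquad\text{and}\qquad\sum_i\Big(\frac{\lambda_i}{1+\lambda_i}\Big)^2\le\Big(\frac56\Big)^2.
\]
\end{prp}
\begin{proof}
It is enough to prove both bounds for every subfamily of $m\le3\delta^{-2}$ of these eigenvalues, because the first bound then rules out a subfamily of size $\lfloor2\delta^{-2}\rfloor+1$. Let $\varphi_1,\dots,\varphi_m$ be corresponding real orthonormal eigenfunctions, and put
\[
 \varepsilon=c\delta^{30},\qquad k=\sum_i\lambda_i\,\varphi_i\otimes\varphi_i,\qquad s=\sum_i\lambda_i^2,\qquad t=\sum_i\lambda_i^4.
\]
We may assume that $s\ge\frac12$, since otherwise both bounds are clear.

Every real function $f$ satisfies $\langle Af,f\rangle\le\iint(1-k)f\otimes f+\varepsilon\int f^2$. Let $Q=\sum_af_a\otimes f_a$ be a positive semidefinite kernel with non-negative entries. Then $\sum_a\langle Af_a,f_a\rangle\ge0$, since this sum is the mean of $Q$ over the edges. Therefore
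\begin{equation}\label{eq:test}
 \iint(1-k)Q\ge-\varepsilon\int Q(y,y)\,d\nu(y).
\end{equation}

We first use \eqref{eq:test} to truncate the eigenfunctions. Let $v_i=\varphi_i1_{\{|\varphi_i|>2/\sqrt\delta\}}$ and $a_i=\|v_i\|_2^2=\langle\varphi_i,v_i\rangle$, so that $\|v_i\|_1\le a_i\sqrt\delta/2$. For $Q=v_i\otimes v_i+|v_i|\otimes|v_i|$ we have $\iint kQ\ge\delta a_i^2$ and $\iint Q\le\delta a_i^2/2$. So \eqref{eq:test} gives $a_i\le4\varepsilon/\delta$. With $\psi_i=\varphi_i-v_i$ and $h=\sum_i\lambda_i\,\psi_i\otimes\psi_i$, it follows that
\[
 \|\psi_i\|_2^2\ge1-4c,\qquad\|h\|_\infty\le12\delta^{-3},\qquad\|k-h\|_2\le12\sqrt c\,\delta^{25/2}.
\]

Next take $Q=h^2(1+h/2)^2$, with pointwise products. This kernel is non-negative, it is positive semidefinite by Schur's product theorem, and $\|Q\|_\infty\lesssim\delta^{-12}$. Hence \eqref{eq:test} gives $\iint(1-h)Q\ge-O(\sqrt c)$. Now $(1-h)Q=h^2-\frac34h^4-\frac14h^5$, and $\iint h^5\ge0$ by Schur's theorem. Since $\|k\|_2^2=s\le3\delta^{-2}$, we obtain
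\begin{equation}\label{eq:upper}
 \frac34\iint h^4\le\iint h^2+O(\sqrt c)\le s+O(\sqrt c).
\end{equation}

For a lower bound we argue as for the Welch--Sidelnikov inequality. Let $u(y)=(\sqrt{\lambda_i}\psi_i(y))_i\in\R^m$, so that $\iint h^4=\|\int u^{\otimes4}\|^2$. Let $\Sigma=\operatorname{diag}(\lambda_i)$, and let $\Theta$ be the tensor with entries $\Sigma_{ij}\Sigma_{i'j'}+\Sigma_{ii'}\Sigma_{jj'}+\Sigma_{ij'}\Sigma_{ji'}$. Then $\|\Theta\|^2=3s^2+6t$ and
\[
 \Big\langle\int u^{\otimes4},\Theta\Big\rangle=3\int\langle\Sigma u,u\rangle^2\ge3\Big(\sum_i\lambda_i^2\|\psi_i\|_2^2\Big)^2\ge3(1-4c)^2s^2.
\]
By the Cauchy--Schwarz inequality, $\iint h^4\ge3(1-4c)^4s^4/(s^2+2t)$. Since $s\ge\frac12$ and $\frac94>2$, comparison with \eqref{eq:upper} gives, for $c$ small enough,
\[
 2s^3\le s^2+2t.
\]
As $t\le s^2$, this implies $s\le\frac32$. Finally, $(1+\lambda)^{-2}\le1-\frac34\lambda^2$ on $[0,1]$ and $s^3\ge2s^2-s$, so
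\[
 \sum_i\frac{\lambda_i^2}{(1+\lambda_i)^2}\le s-\tfrac34t\le s+\tfrac38s^2-\tfrac34s^3\le\tfrac74s-\tfrac98s^2\le\tfrac{49}{72}<\tfrac{25}{36}.\qedhere
\]
\end{proof}

\subsection{From a one-sided gap to a contractive Green operator}
\begin{thm}\label{thm:contractive}
Let $X$ be a Banach space, and let $\delta\in(0,1)$ satisfy $\Delta_X(\delta/4)\le\frac1{120}$. If $\mu_2(L)\le c\delta^{30}$, then $\|G\|_X<1$.
\end{thm}
\begin{proof}
Write $A-P=E-K$, where $-K$ is the spectral part of $A$ below $-\delta$. Then $\|E\|\le\delta$. By Proposition \ref{prp:negative} and \eqref{eq:HS}, $\|E^{\mathrm{abs}}\|\le2+\sqrt2$. So Lemma \ref{lem:density} gives $\|E\|_X\le\frac1{30}$.

Let $R=(1+K)^{-1}$. Again by Proposition \ref{prp:negative} and \eqref{eq:HS}, $\|R-1\|_X\le\frac56$, and hence $\|R\|_X\le2$. Since $G=R-1+\sum_{n\ge1}(RE)^nR$, we conclude that $\|G\|_X\le\frac56+\frac17<1$.
\end{proof}

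\section{Proofs of Theorem \ref{thm:green} and Theorem \ref{thm:onesided}}\label{sec:fixed}
For a $2$-complex $M$, let $L_x$ be the link of the vertex $x$, and let $\cT$ be the set of ordered triples $(x,y,z)$ that span a triangle.

\begin{proof}[Proof of Theorem \ref{thm:green}]
Give $\Gamma\backslash\cT$ the probability measure in which the orbit of $t$ has mass proportional to $1/|\Gamma_t|$. This measure is invariant under permutations of $(x,y,z)$. Its integral is a weighted average, over the orbits of vertices $x$, of the mean over the oriented edges $(y,z)$ of $L_x$.

Fix an affine isometric action on $X$. For $X$-valued functions of vertices or of oriented edges that are equivariant for its linear part, let $\|\cdot\|$ be the $L^p$-norm for this measure. For such a function $b$ of oriented edges, $b^*(x,y)=b(y,x)$ satisfies $\|b^*\|=\|b\|$. Let $A,P,G$ act on $b$ by applying $A_{L_x},P_{L_x},G_{L_x}$ to $b(x,\cdot)$. By assumption, $G$ has norm $\gamma<1$.

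Let $f$ be a function of vertices that is equivariant for the affine action or for its linear part. Put
\[
 df(x,y)=f(y)-f(x),\qquad\cA f(x)=\int_{L_x}f\,d\nu,\qquad g=\cA f-f.
\]
We claim that
\begin{equation}\label{eq:coercive}
 \|df\|\le K\|dg\|,\qquad\text{where }K=\frac{1+\gamma}{1-\gamma}.
\end{equation}
Let $s=(A-P)df$. Then $s(x,y)=w(x,y)-\cA f(x)$, where $w(x,y)$ is the mean of $f(z)$ over the triangles $\{x,y,z\}$. As $w$ is symmetric, we have $s-s^*=d\cA f=df+dg$. Since $A-P=G(1-A+P)$, it follows that
\[
 s=G(df-s)=-G(s^*+dg).
\]
Thus $\|s\|\le\frac\gamma{1-\gamma}\|dg\|$, and $\|df\|\le2\|s\|+\|dg\|$ gives \eqref{eq:coercive}.

Now let $f$ be equivariant for the affine action. Such maps exist because the stabilizers are finite. Fix an integer $n\ge8K^2$, and set $f'=\frac1n\sum_{k<n}\cA^kf$ and $g'=\cA f'-f'$. Then $\cA g'-g'=(\cA^ng-g)/n$. By Jensen's inequality, $\cA$ is a contraction and $\|g\|\le\|df\|$. Applying \eqref{eq:coercive} to $f'$ and then to $g'$, we obtain
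\[
 \|df'\|\le K^2\|d(\cA g'-g')\|\le\frac{4K^2}n\|g\|\le\frac12\|df\|.
\]
Moreover, $\|f'-f\|\le n\|df\|$. Iterating $f\mapsto f'$ therefore produces a Cauchy sequence of equivariant maps whose limit $f_\infty$ satisfies $df_\infty=0$. Since $M$ is connected, $f_\infty$ is constant, and its value is a fixed point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:onesided}]
Choose $\delta$ as in Theorem \ref{thm:contractive}, put $\varepsilon(X)=c\delta^{30}$, and apply Theorem \ref{thm:green} with $p=2$. If $\Delta_X(t)\le t^\theta$, one can take $\delta=4\cdot120^{-1/\theta}$.
\end{proof}

\section{From local Hilbertian seminorms to superreflexive spaces}\label{sec:gluing}

\subsection{Almost Hilbertian spaces}
\begin{dfn}
An \emph{$\eta$-gauge} on a vector space is a function $x\mapsto[x]$, positive for $x\ne0$, such that $[\lambda x]=|\lambda|[x]$ and
\[
 [x+y]\le(1+\eta)([x]+[y]),\qquad[x+y]^2+[x-y]^2\le2(1+\eta)([x]^2+[y]^2).
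\]
Its \emph{envelope} is $\|x\|=\inf\{\sum_i[x_i]:x=\sum_ix_i\}$, where the sums are finite.
\end{dfn}

\begin{lem}\label{lem:gauge}
There is an $\eta_0>0$ such that the envelope of every $\eta_0$-gauge satisfies $\|x\|\le[x]\le10\|x\|$ and has a superreflexive completion.
\end{lem}
\begin{proof}
The first assertion holds for all $\eta\le0.1$, by an argument in the style of \cite{Kal}. By induction on $k$, the mean of $[\sum_{i\le2^k}\pm y_i]^2$ over all signs is at most $1.1^k\sum_i[y_i]^2$.

Let $x_1,\dots,x_{2^k}$ have gauge at most $1$, and select one vector from each pair $x_{2i-1},x_{2i}$. The mean of the selected vectors differs from the mean of all the vectors by $2^{1-k}\sum_i\pm\frac12(x_{2i-1}-x_{2i})$. For a suitable selection, this difference has gauge at most $1.1\,(3/4)^{k-1}$. Repeating this, we write the mean of the $x_i$ as $z_0+\dots+z_k$, with $[z_0]\le1$ and $[z_j]\le1.1\,(3/4)^{j-1}$ for $j\ge1$. Its gauge is thus at most $\sum_j1.1^{j+1}[z_j]\le9$. By dyadic approximation, every convex combination of vectors of gauge at most $1$ has gauge at most $10$. Hence $[x]\le10\|x\|$.

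Suppose that for every $n\ge10$ there is a space $E_n$ with a $\frac1n$-gauge whose envelope has a non-superreflexive completion. By James's theorem, an ultraproduct of the normed spaces $E_n$ contains bounded sequences with $\langle\xi_i,x_j\rangle=\frac121_{i\le j}$, so it is not reflexive. But the limit of the gauges is an equivalent norm on this ultraproduct. It satisfies the parallelogram inequality, and hence the parallelogram identity (substitute $x\pm y$). This is a contradiction.
\end{proof}

We call a norm on a finite-dimensional space \emph{almost Hilbertian} if it is the envelope of an $\eta_0$-gauge. An $\ell^2$-sum of $\eta_0$-gauges is an $\eta_0$-gauge. Consequently, \emph{every $\ell^2$-sum of almost Hilbertian spaces is superreflexive}.

\subsection{The gluing construction}
\begin{prp}\label{prp:gluing}
There is a universal $\eta_1\in(0,1)$, and for every $\Lambda\ge1$ an integer $s\ge\Lambda$, with the following property. Let $I$ be a finite set. For each $S\subset I$ with $|S|\le5s$, let $N_S$ be a Hilbertian seminorm on $\C^S$ such that $N_S\le\Lambda\|\cdot\|_2$ and
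\begin{equation}\label{eq:compatible}
 (1+\eta_1)^{-1}N_S(x)\le N_{S'}(x)\le(1+\eta_1)N_S(x)\qquad(S\subset S',\ x\in\C^S).
\end{equation}
Then $\C^I$ has an almost Hilbertian norm such that:
\begin{enumerate}[(i)]
\item If $|S|\le\Lambda$ and $x\in\C^S$, then $\|x\|\lesssim\|x\|_2+N_S(x)\lesssim\|x\|$.
\item For every $x\in\C^I$ there is an $\hat x$ with $|\supp\hat x|\le s$ and $\|x-\hat x\|_\infty\le\Lambda^{-2}\|x\|_2$, such that $\|x\|_2+N_S(\hat x)\lesssim\|x\|$ whenever $\supp\hat x\subset S$ and $|S|\le5s$.
\end{enumerate}
\end{prp}
\begin{proof}
Let $\ell=\Lambda^2/\eta_1$, $s=\lceil e^{2\ell}\rceil$, and $\chi(t)=\max(0,1+\ell^{-1}\log t)$ for $t\in[0,1]$. Following Kalton and Peck \cite{KP}, put $\hat0=0$ and
\[
 \hat x_i=\chi\Big(\frac{|x_i|}{\|x\|_2}\Big)x_i,\qquad[x]=\big(\|x\|_2^2+N_{\supp\hat x}(\hat x)^2\big)^{1/2}.
\]
The vector $\hat x$ has at most $s$ non-zero coordinates. Since $t\log(1/t)\le1/e$, we have $\|x-\hat x\|_\infty\le\|x\|_2/\ell$.

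We show that $[\cdot]$ is an $\eta_0$-gauge. Fix $x,y$, not both zero, and put $w_i=|x_i|+|y_i|$ and $\psi_i=\chi(w_i/\|w\|_2)$. For $z\in\{x,y,x+y,x-y\}$ we have $|z_i|\le w_i$, and so
\[
 |\hat z_i-\psi_iz_i|\le\frac{|z_i|}\ell\Big(\log\frac{w_i}{|z_i|}+\log\frac{\|w\|_2}{\|z\|_2}\Big)
\]
whenever $z_i\ne0$. Hence $\|\hat z-\psi z\|_2\le\|w\|_2/\ell$. Let $S$ be the union of the supports of $\psi$ and of the four vectors $\hat z$. Then
\[
 H(v)=\big(\|v\|_2^2+N_S(\psi v)^2\big)^{1/2}
\]
is a Hilbertian norm on $\C^I$. For each of the four vectors $z$, the number $[z]$ is within a factor $1+\eta_1$ of $(\|z\|_2^2+N_S(\hat z)^2)^{1/2}$. This in turn differs from $H(z)$ by at most $\Lambda\|w\|_2/\ell\le\eta_1(H(x)+H(y))$. Thus
\[
 \big|[z]-H(z)\big|\lesssim\eta_1(H(x)+H(y)).
\]
If $\eta_1$ is small enough in terms of $\eta_0$, the two gauge inequalities for $x,y$ follow from the triangle inequality and the parallelogram identity for $H$.

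Take the envelope of $[\cdot]$. Assertion (ii) follows from Lemma \ref{lem:gauge} and \eqref{eq:compatible}. So does (i), because in that case $N_S(x-\hat x)\le\Lambda^{3/2}\|x-\hat x\|_\infty\le\|x\|_2$.
\end{proof}

\section{Graphs of large girth: embeddings and norms}\label{sec:girth}
A \emph{rooted forest} in a finite graph is an induced subgraph without cycles, with a root in each component. We write $p(x)$ for the parent of a vertex $x$ that is not a root. A rooting of a forest induces a rooting of every subforest, with the same parent map wherever that is defined. In a graph of degree at most $D$, the $R$-neighbourhood of a set of at most $n$ vertices is a forest once the girth is large in terms of $D$, $R$ and $n$.

We apply Proposition \ref{prp:gluing} twice, each time to seminorms on rooted forests that hardly depend on the roots.

\subsection{Coarse embeddings}
\begin{prp}\label{prp:embedding}
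For all $D\ge2$ and $r\in(0,1)$ there are $R$ and $g$ with the following property. If $L$ is a finite graph with vertex set $V$, degrees at most $D$ and girth at least $g$, then $\C^V$ has an almost Hilbertian norm such that
\[
 \|\delta_x-\delta_y\|\lesssim1\ \text{ if }d(x,y)=1,\qquad\|\delta_x-\delta_y\|\gtrsim(1-r)^{-1/2}\ \text{ if }d(x,y)\ge R.
\]
\end{prp}
\begin{proof}
\emph{Step 1: the operators of Pytlik and Szwarc \cite{PS}.} For a rooted forest $F$, define $T$ on $\ell^2(F)$ by $T\delta_x=\delta_{p(x)}$, and $T\delta_x=0$ at the roots. For $|z|<1$, let $D_z$ be the diagonal operator equal to $1$ at the roots and to $\sqrt{1-z^2}$ elsewhere. Put $W_z=D_z(1-zT)^{-1}$. Summing over the common ancestors of $x$ and $y$ gives
\begin{equation}\label{eq:bilinear}
 \sum_{v}(W_z\delta_x)(v)\,(W_z\delta_y)(v)=z^{d_F(x,y)},
\end{equation}
which is read as $0$ if $x$ and $y$ are in different components.

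Let $T'$ and $W'_z$ correspond to another choice of roots, and put $U_z=W'_zW_z^{-1}$. By \eqref{eq:bilinear}, $U_z$ is unitary for real $z$. The operator $T'-T$ has norm at most $2$. Its range consists of functions supported on the paths from the old roots to the new ones, and $T'$ acts on these functions as a contraction. Hence
\[
 \|(1-zT')^{-1}(1-zT)\|=\|1+z(1-zT')^{-1}(T'-T)\|\le\frac{1+|z|}{1-|z|}.
\]
So $U_z$ is bounded on compact subsets of the disc, uniformly in the forest and the roots. By Cauchy's estimates, there is a convex open neighbourhood $\Omega$ of $[0,r]$, relatively compact in the disc and depending only on $r$, on which $\|U_z\|\le1+\eta_1$.

\emph{Step 2: the seminorms.} Let $m$ be the sum of the Dirac mass at $r$ and a positive multiple of area measure on $\Omega$. Choose the multiple so small, depending only on $r$, that the area part of $\int\|W_z\delta_x\|_2^2\,dm(z)$ is always at most $1-r$.

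There is an integer $R\ge1$ such that no holomorphic function $h$ on $\Omega$ satisfies both $\int|h|\,dm\le1$ and $h(z)=2+O(z^R)$ at $0$. Otherwise, by Montel's theorem, a sequence of functions with $|h(r)|\le1$ would converge locally uniformly to the constant $2$.

If the rooted forest $F$ contains the $R$-neighbourhood of the support of $a\in\C^V$, put
\[
 N_F(a)^2=\inf\int\|\Phi(z)\|_2^2\,dm(z),
\]
where $\Phi\colon\Omega\to\ell^2(V)$ ranges over the holomorphic maps with $\Phi(z)=W_za+O(z^R)$. This is a quotient of a Hilbertian norm composed with a linear map, so it is a Hilbertian seminorm. It depends only on the first $R$ Taylor coefficients of $W_za$. Hence it does not change when $F$ is replaced by a smaller such forest with the induced rooting. Multiplying $\Phi$ by $U_z$, extended by the identity outside $F$, shows that a change of roots alters $N_F$ by a factor at most $1+\eta_1$. Taking for $\Phi$ the Taylor polynomial shows that $(1-r)^{-1/2}N_F\le\Lambda\|\cdot\|_2$ for some $\Lambda\ge2$ depending only on $D$ and $r$.

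If $x$ and $y$ are adjacent, the choice $\Phi(z)=W_z(\delta_x-\delta_y)$ gives
\[
 N_F(\delta_x-\delta_y)^2\le2(1-r)+4(1-r).
\]
If $d(x,y)\ge R$, then by \eqref{eq:bilinear} every admissible $\Phi$ satisfies $\sum_v\Phi(z)(v)^2=2+O(z^R)$. By the choice of $R$, this forces $N_F(\delta_x-\delta_y)\ge1$.

\emph{Step 3: gluing.} Let $s$ correspond to $\Lambda$ in Proposition \ref{prp:gluing}. Take $g$ so large that the $R$-neighbourhood $F_S$ of every set $S$ of at most $5s$ vertices is a forest, and root each $F_S$ arbitrarily. Apply Proposition \ref{prp:gluing}(i) to $N_S=(1-r)^{-1/2}N_{F_S}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:girth}]
Fix $k\ge1$. By Proposition \ref{prp:embedding}, there is an $R_k$ such that all but finitely many $L_n$ admit a $1$-Lipschitz map $f_{n,k}$ to an almost Hilbertian space $E_{n,k}$ with $\|f_{n,k}(x)-f_{n,k}(y)\|\ge k2^k$ whenever $d(x,y)\ge R_k$. For the remaining $n$ take $E_{n,k}=0$, and enlarge $R_k$ beyond the diameters of these graphs.

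The maps $f_n=(2^{-k}f_{n,k})_k$ into the $\ell^2$-sum of all the $E_{n,k}$ are $1$-Lipschitz, and $\|f_n(x)-f_n(y)\|\ge k$ if $d(x,y)\ge R_k$. This sum is superreflexive, so it has an equivalent uniformly convex norm, which we may take smaller than the original one.
\end{proof}

\subsection{Norms adapted to non-backtracking walks}
For a function $\varphi$ on the oriented edges of a graph, put
\[
 B\varphi(y,z)=\sum_{x\sim y,\ x\ne z}\varphi(x,y).
\]
Let $J_y$ be multiplication by the indicator function of the oriented edges that contain $y$. The essential feature of the next result is that its constants do not depend on $D$.

\begin{prp}\label{prp:local}
For every $D\ge2$ there is a $g(D)\ge20$ with the following property. If $L$ is a finite $D$-regular graph of girth at least $g(D)$, then the functions on its oriented edges carry an $\operatorname{Aut}(L)$-invariant almost Hilbertian norm such that $\|\varphi\|_2\lesssim\|\varphi\|$ and, for all vertices $r,y$ and $0\le j\le3$,
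\begin{gather}
 \sum_{v:\,d(v,r)\le1}\Big(\sum_{z\sim v,\ z\ne r}|B^j\varphi(z,v)|^2+\Big|\sum_{z\sim v,\ z\ne r}B^j\varphi(z,v)\Big|^2\Big)\lesssim\|\varphi\|^2,\label{eq:inward}\\
 \|J_y\varphi\|^2\lesssim\sum_{z\sim y}\big(|\varphi(z,y)|^2+|\varphi(y,z)|^2\big)+\Big|\sum_{z\sim y}\varphi(z,y)\Big|^2\lesssim\|\varphi\|^2.\label{eq:star}
\end{gather}
\end{prp}
\begin{proof}
Define $\gamma>0$ by $\frac{1+\gamma}{1-\gamma}=1+\eta_1$. Let $F$ be a rooted forest containing the $6$-neighbourhood of the edges in $\supp\varphi$. Put $T_0\varphi=\varphi$, and define functions on the vertices by
\[
 T_1\varphi(y)=\sum_{p(z)=y}\varphi(z,y),\qquad T_{j+1}\varphi(y)=\sum_{p(z)=y}T_j\varphi(z)\quad(j\ge1).
\]
Let $N_F(\varphi)^2=\sum_{j=0}^4\gamma^{2j}\|T_j\varphi\|_2^2$. Then $N_F\le\Lambda\|\cdot\|_2$ with $\Lambda=5D^4$, and $N_F(\varphi)$ does not change when we pass to a smaller such forest with the induced rooting.

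Let $T'_j$ and $N'_F$ correspond to other roots. In a given component, let $y_0,\dots,y_n$ be the path from the old root to the new one. For $j\ge1$, the function $T'_j\varphi-T_j\varphi$ vanishes off these paths. At $y_i$ it equals $\varphi(y_{i-1},y_i)-\varphi(y_{i+1},y_i)$ if $j=1$, and $T'_{j-1}\varphi(y_{i-1})-T_{j-1}\varphi(y_{i+1})$ if $j\ge2$, where undefined terms are omitted. Hence
\[
 \|T'_j\varphi-T_j\varphi\|_2\le\|T'_{j-1}\varphi\|_2+\|T_{j-1}\varphi\|_2.
\]
It follows that $N'_F-N_F\le\gamma(N'_F+N_F)$, that is, $N'_F\le(1+\eta_1)N_F$. If the girth is large in terms of $D$, Proposition \ref{prp:gluing} therefore applies, with $I$ the set of oriented edges and with $N_S$ defined by the $6$-neighbourhood of $S$.

The left-hand side of \eqref{eq:inward} is the square of a seminorm $\Theta(\varphi)$, and $\Theta(\varphi-\hat\varphi)\le2D^5\|\varphi-\hat\varphi\|_\infty\le\|\varphi\|_2$. Let $S$ consist of $\supp\hat\varphi$ and one edge at $r$, and root its $6$-neighbourhood $F$ so that $r$ is a root. In \eqref{eq:inward}, the vertex $z$ then runs over the children of $v$. We have $B^j\hat\varphi(z,v)=T_j\hat\varphi(z)$ for $j\ge1$, and $\sum_zB^j\hat\varphi(z,v)=T_{j+1}\hat\varphi(v)$ for $j\ge0$. Thus $\Theta(\hat\varphi)\lesssim N_F(\hat\varphi)\lesssim\|\varphi\|$, which proves \eqref{eq:inward}.

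For the first inequality in \eqref{eq:star}, use Proposition \ref{prp:gluing}(i) and take $y$ as the root. Then $T_1J_y\varphi=(\sum_z\varphi(z,y))\delta_y$, and $T_jJ_y\varphi=0$ for $j\ge2$. The second inequality follows from $\|\varphi\|_2\lesssim\|\varphi\|$ and \eqref{eq:inward} with $r=y$ and $j=0$.

Finally, replace the gauge by the quadratic mean of its translates under $\operatorname{Aut}(L)$. This is an invariant $\eta_0$-gauge, and by Lemma \ref{lem:gauge} its envelope satisfies the same estimates.
\end{proof}

\section{Actions without fixed points}\label{sec:actions}
Theorem \ref{thm:counter} is a consequence of the following result, in which the modulus of convexity is independent of the degree.

\begin{thm}\label{thm:action}
There are universal constants $q$ and $\rho$ with the following property. Let $D\ge2$, and let $\Gamma$ act geometrically on a simply connected $2$-complex $M$ whose links are $D$-regular of girth at least $g(D)$. Then $\Gamma$ has an affine isometric action without fixed point on the dual of a $(q,\rho)$-convex Banach space. It also has one on $\ell^p$ for every finite $p>2\log_2(2D)$.
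\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $D-1$ be a prime congruent to $1$ modulo $4$. By \cite{LPS}, there is a finite $D$-regular Cayley graph $L$ of girth at least $g(D)$ with $\|A_L-P_L\|\le2/\sqrt D$. By \cite[Theorem 2]{BS}, for every finite Cayley graph $L$ of girth at least $6$, there is a contractible $2$-complex whose links are all isomorphic to $L$ and on which some group acts geometrically. Call this group $\Gamma_D$. It is hyperbolic, since the girth is at least $7$ \cite{JS}.

By Theorem \ref{thm:action}, $\Gamma_D$ acts without fixed point on $E_D^*$ for a $(q,\rho)$-convex space $E_D$. Let $X$ be the dual of the $\ell^q$-sum of the spaces $E_D$. It is superreflexive, and $\Gamma_D$ acts on it without fixed point through the summand $E_D^*$. Renorming $X$ as in Section \ref{subsec:convex} proves (i).

For (ii), if $p$ is large we can choose $D$ as above with $\frac182^{p/2}<D<\frac122^{p/2}$. Then $p>2\log_2(2D)$ and $2/\sqrt D\le6\cdot2^{-p/4}$.
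\end{proof}

It remains to prove Theorem \ref{thm:action}. We construct an equivariant family of exponentially decaying scalar cocycles, and then a norm in which they assemble into a vector-valued cocycle.

\subsection{Galleries}
Fix a vertex $o$. Call $|v|=d(o,v)$ the level of $v$, and let $\pi(v)=\pi_o(v)$ be the set of neighbours of $v$ of level $|v|-1$. The complex $M$ is systolic, so the projection lemma for balls \cite[Section 7]{JS} gives:
\begin{enumerate}
\item[(P1)] If $v\ne o$, then $\pi(v)$ is a vertex or an edge of $L_v$.
\item[(P2)] An edge whose endpoints have the same level lies in exactly one triangle whose third vertex has lower level.
\end{enumerate}
By (P2), a neighbour of $x$ of level $|x|$ is adjacent to $\pi(x)$ in $L_x$. Together with (P1), this yields:
\begin{enumerate}
\item[(P3)] Let $x\ne o$, and let $z\in L_x$ be at distance at least $2$ from $\pi(x)$ in $L_x$. Then $x\in\pi(z)$, and any other element of $\pi(z)$ is adjacent in $L_x$ both to $z$ and to $\pi(x)$.
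\end{enumerate}

A \emph{gallery} of length $k\ge0$ is a sequence $e_0,t_1,e_1,\dots,t_k,e_k$ in which $e_{i-1}$ and $e_i$ are distinct edges of the triangle $t_i$, and $t_i\ne t_{i+1}$. It is \emph{straight} if no vertex belongs to four consecutive edges. Let $z_i$ be the vertex of $t_i$ opposite to $e_{i-1}$.

\begin{lem}\label{lem:gallery}
Consider a straight gallery with $e_0=\{o,o_1\}$, and let $1\le i\le k$.
\begin{enumerate}[(i)]
\item If $e_{i-1}=\{x,y\}$, then $(y,z_i)$ is the last edge of a non-backtracking path in $L_x$ of length at most $4$ that meets $\pi(x)$ exactly in its first vertex. Here $\pi(o)$ is to be read as $\{o_1\}$.
\item We have $|z_i|=1+\min_{x\in e_{i-1}}|x|$ and $\pi(z_i)\subset e_{i-1}$.
\end{enumerate}
Moreover, any two edges are joined by at most one straight gallery.
\end{lem}
\begin{proof}
We prove (i) and (ii) by induction on $i$. Let $j$ be minimal such that $x$ belongs to $e_j,\dots,e_{i-1}$, so that $i-j\le3$. If $j=0$, the triangles $t_1,\dots,t_i$ give a non-backtracking path in $L_x$ that starts in $\pi(x)$. If $j\ge1$, then $x=z_j$. In that case $t_j,\dots,t_i$ give a non-backtracking path whose first edge $e_{j-1}$ contains $\pi(x)$, and we delete this edge if the second vertex lies in $\pi(x)$. Since the girth is large, the path does not return to $\pi(x)$. This proves (i).

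For (ii), choose $x$ with $|x|\le|y|$. The case $x=o$ is clear. Otherwise $y\notin\pi(x)$, so the path in (i) has length at least $2$. By the girth assumption, it is the unique shortest path from $\pi(x)$ to $z_i$. Now (ii) follows from (P3).

For uniqueness, let $k\ge1$, and write $e_{k-1}=\{x,y\}$ and $e_k=\{x,z_k\}$. We show that $e_0$ and $e_k$ determine $x$ and $y$. If the endpoints of $e_k$ have different levels, then $x$ is the lower one by (ii). By (i), $y$ is the neighbour of $z_k$ in $L_x$ that is closer to $\pi(x)$. Also, (i) excludes $(x,z_k)=(o,o_1)$, so $e_k\ne e_0$. If the endpoints of $e_k$ have the same level, then by (ii) $y$ is the vertex given by (P2). By (i), $x$ is the endpoint of $e_k$ that is closer to $\pi(y)$ in $L_y$. So the gallery can be reconstructed backwards from $e_k$.
\end{proof}

\subsection{Scalar cocycles}\label{subsec:cocycles}
Suppose that the first edge $e_0=(x_0,y_0)$ of a gallery is oriented. Orient each $e_i=(x_i,y_i)$ so that either $x_i=x_{i-1}$ or $y_i=y_{i-1}$, and record the letter $0$ in the first case and $1$ in the second. This gives a word $u\in\{0,1\}^k$. The \emph{weight} of the gallery is the probability $m(u)$ that $u$ is a prefix of an infinite concatenation of independent uniform blocks from $\{01,10\}$. Thus
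\[
 m(u)=m(u0)+m(u1),\qquad\sum_{u\in\{0,1\}^k}m(u)=1,\qquad m(u)\le2^{-k/2}.
\]
A word of positive weight has no three equal consecutive letters, so galleries of positive weight are straight.

For an oriented edge $e$, let $c_e(x,y)$ be the total weight of the galleries from $e$ to $(x,y)$, minus that of the galleries from $e$ to $(y,x)$. By Lemma \ref{lem:gallery}, at most one gallery contributes. For every triangle $t=\{x,y,z\}$,
\begin{equation}\label{eq:closed}
 c_e(x,y)+c_e(y,z)+c_e(z,x)=0.
\end{equation}
Indeed, consider a gallery that ends at an edge of $t$, say at $(x,y)$, and does not have $t$ as its last triangle. It has two extensions across $t$, ending at $(x,z)$ and at $(z,y)$. Together, these three galleries contribute $m(u)-m(u0)-m(u1)=0$. Every gallery ending at an edge of $t$ belongs to exactly one such triple.

\begin{lem}\label{lem:unbounded}
Let $\Gamma$ act by linear isometries on a reflexive space $E$. Suppose that $E$ is the closed span of an equivariant family $(a_e)$ indexed by the oriented edges, and that for every oriented edge $e'$ there is a $b(e')\in E^*$ with $\langle b(e'),a_e\rangle=c_e(e')$ for all $e$. Then $\Gamma$ does not have property (F$_{E^*}$).
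\end{lem}
\begin{proof}
The map $b$ is equivariant and antisymmetric, and it is closed by \eqref{eq:closed}. As $M$ is simply connected, $b=df$ for a map $f$ from the vertices to $E^*$. This map is equivariant for an affine isometric action whose linear part is the dual representation. If that action has a fixed point, then $f$ is bounded by cocompactness. The family $(a_e)$ is bounded for the same reason.

Choose a path $x_0,x_1,\dots$ in $M$ such that $x_{j-1}$ and $x_{j+1}$ are at distance $6$ in $L_{x_j}$, and put $e^j=(x_j,x_{j+1})$. Fix $i$ and take $o=x_i$. By (P3) and induction, $\pi(x_j)=\{x_{j-1}\}$ for $j>i$. If a straight gallery joined $e^i$ to $e^j$ with $j>i$, Lemma \ref{lem:gallery} would put $x_{j+1}$ within distance $4$ of $x_{j-1}$ in $L_{x_j}$. So there is no such gallery, and by reversal there is none from $e^j$ to $e^i$.

Thus $c_{e^i}(e^j)=1_{i=j}$, and $\langle f(x_j)-f(x_0),a_{e^i}\rangle=1_{i<j}$. The two iterated limits differ, so $f$ is unbounded.
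\end{proof}

At most $2(2D)^k$ oriented edges are joined to a given edge by a gallery of length $k$. Hence $(c_e(e'))_e$ is $p$-summable if $p>2\log_2(2D)$. Lemma \ref{lem:unbounded}, applied to $E=\ell^{p/(p-1)}$ and $a_e=\delta_e$, proves the last assertion of Theorem \ref{thm:action}.

\subsection{A uniformly bounded representation}
On finitely supported functions on $\cT$, define
\[
 (\sigma h)(x,y,z)=h(y,x,z),\qquad(\beta h)(x,y,z)=\sum_{y'\ne z}h(x,y',y).
\]
We think of $(x,y,z)$ as a triangle entered through the edge $(x,y)$, so that $\beta$ continues a gallery by one step around $x$. For a vertex $v$, define two functions on the oriented edges of $L_v$ by
\[
 h_v(y,z)=h(v,y,z),\qquad h^v(z,y)=h(y,z,v).
\]
The definitions give
\begin{equation}\label{eq:recursion}
 (\beta h)_v=Bh_v,\qquad(\sigma\beta h)_v=Bh^v.
\end{equation}
Let $\cW$ be the set of words in $\sigma$ and $\beta$, including the empty word, that contain neither $\sigma\sigma$ nor $\beta\beta\beta$. Let $|w|$ be the number of letters $\beta$ in $w$.

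For each isomorphism class of graphs as in Proposition \ref{prp:local}, fix once and for all a norm as provided there. We use these norms on the links. Let $U_o$ be multiplication by the indicator function of the oriented edges of $L_v$ that are disjoint from $\pi_o(v)$, where now $\pi_o(o)=\emptyset$. For $\kappa\in(0,1)$ and a finitely supported function $a$ on $\cT$, put
\[
 \|a\|_o^2=\sum_v\big(\|a_v\|^2+\|(\sigma a)_v\|^2\big)+\sum_{w\in\cW}\kappa^{2|w|}\sum_v\|U_o(wa)^v\|^2.
\]

\begin{prp}\label{prp:basepoint}
There is a universal $\kappa$ such that $\|a\|_o\lesssim\|a\|_{o'}$ for all vertices $o,o'$ and all $a$. Moreover,
\begin{equation}\label{eq:sandwich}
 \kappa^{|w|}\|wa\|_\infty\lesssim\|a\|_o\lesssim\|a\|_1\qquad(w\in\cW).
\end{equation}
\end{prp}
\begin{proof}
For the first assertion, we restrict the sums to $|w|\le n$, which makes them finite, and prove a bound that is independent of $n$. Levels and $\pi$ refer to $o$.

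\emph{Step 1: a local quadratic form.} For adjacent vertices $y,v$ with $|v|\le|y|$, let $Z(y,v)$ be the set of neighbours $z$ of $v$ in $L_y$ with $|z|\ge|y|$. Put
\[
 Q_y(\varphi)=\sum_{v\sim y,\ |v|\le|y|}\Big(\sum_{z\in Z(y,v)}|\varphi(z,v)|^2+\Big|\sum_{z\in Z(y,v)}\varphi(z,v)\Big|^2\Big),
\]
and $Q(h)=\sum_yQ_y(h_y)$. By (P1) and (P2), either $v$ has a unique neighbour $r\in\pi(y)$ in $L_y$, or $\pi(y)=\{v\}$, in which case we put $r=v$. In both cases $Z(y,v)$ consists of the neighbours of $v$ other than $r$. As $\pi(y)$ has at most two elements, \eqref{eq:inward} gives
\begin{equation}\label{eq:Q1}
 Q_y(B^j\varphi)\lesssim\|\varphi\|^2\qquad(0\le j\le3).
\end{equation}
If $1\le j\le3$ and $z\in Z(y,v)$, then $B^j\varphi(z,v)$ involves only edges whose endpoints are equal to $z$ or are at distance at least $2$ from $r$. These edges are disjoint from $\pi(y)$. Hence
\begin{equation}\label{eq:Q2}
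 Q_y(B^j\varphi)=Q_y(B^jU_o\varphi)\lesssim\|U_o\varphi\|^2\qquad(1\le j\le3).
\end{equation}

\emph{Step 2: changing the base point.} On $L_v$, the operator $U_{o'}$ is the product of the operators $1-J_y$ for $y\in\pi_{o'}(v)$. There are at most two factors, and they are uniformly bounded by \eqref{eq:star}. The same holds for $U_o$. Writing $U_o=U_oU_{o'}+(1-U_{o'})U_o$, we obtain
\[
 \|U_oh^v\|^2\lesssim\|U_{o'}h^v\|^2+\sum_{y\sim v}\|J_yU_oh^v\|^2.
\]
A term in the last sum vanishes unless $|y|\ge|v|$. In that case, by \eqref{eq:star},
\[
 \|J_yU_oh^v\|^2\lesssim\sum_z\big(|h(y,z,v)|^2+|h(z,y,v)|^2\big)+\Big|\sum_zh(y,z,v)\Big|^2,
\]
where $z$ ranges over the neighbours of $v$ in $L_y$ with $|z|\ge|v|$. This range consists of $Z(y,v)$ and at most one more vertex. Moreover, each square $|h(y,z,v)|^2$ with $|y|,|z|\ge|v|$ is a term of $Q(h)$ if $|z|\ge|y|$, and a term of $Q(\sigma h)$ otherwise. Summing over $y$ and $v$, we conclude that
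\begin{equation}\label{eq:change}
 \sum_v\|U_oh^v\|^2\lesssim\sum_v\|U_{o'}h^v\|^2+Q(h)+Q(\sigma h).
\end{equation}

\emph{Step 3: absorbing the error.} Left multiplication by $\sigma$, with the rule $\sigma\sigma=1$, permutes $\cW$ and preserves $|w|$. So \eqref{eq:change} gives
\[
 \|a\|_o^2\lesssim\|a\|_{o'}^2+\sum_w\kappa^{2|w|}Q(wa).
\]
For the six words $\beta^j$ and $\beta^j\sigma$ with $0\le j\le2$, \eqref{eq:recursion} and \eqref{eq:Q1} give $Q(wa)\lesssim\|a\|_{o'}^2$. Every other word has the form $w=\beta^j\sigma\beta w'$ with $0\le j\le2$ and $w'\in\cW$. Then $(wa)_y=B^{j+1}(w'a)^y$ by \eqref{eq:recursion}, and \eqref{eq:Q2} gives
\[
 Q(wa)\lesssim\sum_y\|U_o(w'a)^y\|^2.
\]
Each $w'$ arises at most three times, and $|w|\ge|w'|+1$. Therefore
\[
 \|a\|_o^2\le C\|a\|_{o'}^2+C\kappa^2\|a\|_o^2,
\]
where $C$ is universal and independent of $\kappa$ and $n$. Choose $\kappa$ with $C\kappa^2\le\frac12$, and let $n\to\infty$.

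\emph{Step 4: proof of \eqref{eq:sandwich}.} We may now choose the base point freely. Taking $o=v$ gives
\[
 |(wa)(y,z,v)|\le\|(wa)^v\|_2\lesssim\kappa^{-|w|}\|a\|_v.
\]
For the upper bound it suffices to consider $a=\delta_t$, and we take for $o$ the first vertex of $t$. Suppose that $(w\delta_t)(y,z,v)\ne0$. Then some straight gallery, starting at the first edge of $t$, enters the triangle $\{y,z,v\}$ through $\{y,z\}$. (One of the two exit edges always keeps it straight.) By Lemma \ref{lem:gallery}(ii), $\emptyset\ne\pi(v)\subset\{y,z\}$. Hence $U_o(w\delta_t)^v=0$ for all $w$ and $v$. The two remaining terms of $\|\delta_t\|_o^2$ are bounded by \eqref{eq:star}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:action}}
Let $Z$ be the $\ell^2$-sum of countably many copies of each of the almost Hilbertian spaces that we have fixed, for all degrees $D$. It is superreflexive and does not depend on $M$. Choose an equivalent $(q_0,\rho_0)$-convex norm on $Z$.

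By its definition, the norm $\|\cdot\|_o$ is induced by a linear embedding into $Z$. Since $\|ga\|_o=\|a\|_{g^{-1}o}$ for $g\in\Gamma$, Proposition \ref{prp:basepoint} shows that $\Gamma$ acts with a universal bound. By Section \ref{subsec:convex}, $\|\cdot\|_o$ is equivalent, with universal constants, to a $\Gamma$-invariant $(q_0,\rho)$-convex norm, where $\rho$ is universal. Let $Y$ be the completion. By \eqref{eq:sandwich}, $\ell^1(\cT)$ injects continuously into $Y$.

Put $\beta_0=\beta$, $\beta_1=\sigma\beta\sigma$ and
\[
 K_k=\sum_{u\in\{0,1\}^k}m(u)\,\beta_{u_k}\cdots\beta_{u_1}.
\]
This is a convex combination of words $w\in\cW$ with $|w|=k$, so $\|K_k\colon Y\to\ell^\infty\|\lesssim\kappa^{-k}$ by \eqref{eq:sandwich}. A matrix entry of $K_k$ is a sum of weights of distinct galleries of length $k$ between two given edges. By the uniqueness in Lemma \ref{lem:gallery}, $\|K_k\colon\ell^1\to\ell^\infty\|\le2^{-k/2}$.

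Choose a universal $\theta\in(0,1)$ with $2^{-(1-\theta)/2}\kappa^{-\theta}<1$, and let $Y_\theta=(\ell^1(\cT),Y)_\theta$. The group $\Gamma$ acts isometrically on $Y_\theta$, which is $(q,\rho)$-convex with $q=q_0/\theta$ by Section \ref{subsec:interpolation}. By interpolation,
\begin{equation}\label{eq:summable}
 \sum_{k\ge0}\|K_k\colon Y_\theta\to\ell^\infty\|<\infty.
\end{equation}

For an oriented edge $e=(x_0,y_0)$, let $a_e=\sum_z\delta_{(x_0,y_0,z)}$. Let $E$ be the closed span of these vectors in $Y_\theta$. Put $D_0=D$, and $D_k=D-1$ for $k\ge1$. Then $D_k^{-1}\sum_z(K_ka_e)(x,y,z)$ is the total weight of the galleries of length $k$ from $e$ to $(x,y)$. By \eqref{eq:summable}, the formula
\[
 \langle b(x,y),a\rangle=\sum_{k\ge0}\frac1{D_k}\sum_z\big((K_ka)(x,y,z)-(K_ka)(y,x,z)\big)
\]
defines an element $b(x,y)\in E^*$, and $\langle b(x,y),a_e\rangle=c_e(x,y)$. The space $E$ is $(q,\rho)$-convex, so Lemma \ref{lem:unbounded} completes the proof. \qed

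\medskip
The girth that we need is very large compared with the degree. Theorem \ref{thm:action} therefore does not apply to random groups in the triangular model, and we leave open whether the application in \cite[Theorem C]{LS} extends beyond uniformly curved spaces.

\begin{qst}
Let $\frac13<d<\frac12$, and let $X$ be superreflexive. Does a random group in the triangular model at density $d$ have property (F$_X$) with probability tending to $1$?
\end{qst}

\end{document}
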